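\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ve}{\varepsilon}
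\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ol}[1]{\overline{#1}}

\title[O-minimal flows on homogeneous spaces]{Peterzil--Steinhorn subgroups and o-minimal flows on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an orbit closure theorem for definable sets. Let \(G\) be a real linear algebraic group, and let \(X\subseteq G\) be definable in an o-minimal structure. Assume that \(X\) contracts no vector in any representation, as is the case when \(X\) lies in a unipotent subgroup. For every lattice \(\Gamma\) and every \(x\in G/\Gamma\), the closure of \(Xx\) consists of \(\ol{X}x\) and finitely many definable families of translates of homogeneous subspaces. The families are described by data that depend only on \(X\). The main step is an equidistribution theorem for definable curves of arbitrary growth, which rests on a one-sided Remez inequality.
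\end{abstract}

\maketitle

\section{Introduction}

Far from the origin, a definable curve in a group looks like a coset. Peterzil and Steinhorn~\cite{PSte} made this precise by attaching a one-dimensional subgroup to every unbounded curve in a group definable in an o-minimal structure. In~\cite{PSmu} this subgroup was identified with the \(\mu\)-stabilizer of the type of the curve at infinity. Kamensky, Starchenko and Ye~\cite{KSY} then carried the construction over to subvarieties of an arbitrary linear algebraic group.

One reason to study these subgroups is that they govern closures in quotients. Let \(X\) be a subset of a group \(G\), and let \(\Gamma\) be a lattice in \(G\). For \(G=\C^n\), Ullmo and Yafaev~\cite{UY} found the closure of the image of \(X\) in \(G/\Gamma\) when \(X\) is an algebraic curve, and raised the problem in higher dimension. Peterzil and Starchenko solved it for algebraic and for definable sets~\cite{PStori}, and later for definable subsets of any unipotent group \(G\)~\cite{PSnil}. In each case, taking the closure adds finitely many definable families of tori or nilmanifolds.

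Is there such a theorem for general \(G\), for instance on the space of lattices \(\SL_n(\R)/\SL_n(\mathbb{Z})\)? Some hypothesis is needed. Of the two curves in \(\SL_2\) examined in~\cite{KSY}, one has a unipotent \(\mu\)-stabilizer and the other a torus, and orbits of tori can have wild closures. Bersudsky, Shah and Xing~\cite{BSX} found a condition that excludes this, and used it to treat curves definable in polynomially bounded structures. We show that the same condition suffices in every dimension and in every o-minimal structure.

\subsection*{Main results}
Fix an arbitrary o-minimal expansion of the real field. Let \(\bG\subseteq\SL_N\) be a connected real algebraic group, and let \(G\) be the identity component of \(\bG(\R)\). A \emph{representation} is a finite-dimensional rational representation over \(\R\), with a Euclidean norm \(|\cdot|\). A set \(X\subseteq G\) is \emph{non-contracting} if \(0\notin\ol{Xv}\) for every non-zero vector \(v\) in every representation of \(\bG\). A definable curve \(\gamma:[t_0,\infty)\to G\) is non-contracting if \(\gamma(t)v\not\to0\) for all such \(v\). Orbits of unipotent groups are closed, so every subset of a unipotent subgroup is non-contracting.

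Let \(\UU\) be the class of subgroups of \(G\) generated by unipotent one-parameter subgroups, including the trivial group. If \(\Gamma\) is a lattice in \(G\), \(x\in G/\Gamma\) and \(H\in\UU\), then by Ratner's theorem~\cite{Rat2} the set \(\ol{Hx}\) is an orbit of a closed connected subgroup, with an invariant probability measure \(m_{H,x}\). Finally, a \emph{clock} is a definable function \(\sigma(t)\) tending to \(+\infty\) with \(t\). We begin with curves.

\begin{thm}\label{thm:curve}
Let \(\gamma\) be a non-contracting definable curve in \(G\). There are \(H\in\UU\) and \(g\in G\) such that, for every lattice \(\Gamma\) and every \(x\in G/\Gamma\), the set of accumulation points of \(\gamma(t)x\) as \(t\to\infty\) is \(g\cdot\ol{Hx}\).

More precisely, there is a clock \(\sigma\) such that, for every vector \(v\) in every representation,
\begin{equation}\label{eq:clock}
\gamma(t)v\text{ is bounded, or }|\gamma(t)v|\ge\sigma(t)^c\text{ for some }c>0\text{ and all large }t.
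\end{equation}
For any such clock, any \(f\in C_c(G/\Gamma)\) and any large \(t_1\),
\[
\lim_{T\to\infty}\frac1{\sigma(T)}\int_{t_1}^T f(\gamma(t)x)\,\sigma'(t)\,dt=\int f(gy)\,dm_{H,x}(y).
\]
\end{thm}

In a polynomially bounded structure one may take \(\sigma(t)=t\). Theorem~\ref{thm:curve} is then the main result of~\cite{BSX}, which extends theorems of Ratner~\cite{Rat2} and Shah~\cite{Shah}. In general a clock is necessary, as the curve \(\log t\) in \(\R/\mathbb{Z}\) shows. Weights of this kind were used by Richter~\cite{Ric} for Hardy sequences in nilmanifolds. For sets of any dimension we prove the following.

\begin{thm}[Main theorem]\label{thm:main}
Let \(X\subseteq G\) be definable and non-contracting. There are groups \(M_1,\dots,M_m\in\UU\) and definable sets \(D_1,\dots,D_m\subseteq G\), with \(\dim D_i<\dim X\), such that for every lattice \(\Gamma\) in \(G\) and every \(x\in G/\Gamma\),
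\[
\ol{Xx}=\ol{X}x\ \cup\ \bigcup_{i=1}^m D_i\cdot\ol{M_ix}.
\]
\end{thm}

When \(G\) itself is unipotent, this is the closure theorem of~\cite{PSnil}. To our knowledge it was not known for semialgebraic subsets of a unipotent subgroup of \(\SL_n(\R)\). In the setting of~\cite{KSY} we obtain a non-commutative form of the theorem of Ullmo and Yafaev.

\begin{cor}\label{cor:complex}
Let \(G\) be a connected complex linear algebraic group, and let \(X\subseteq G\) be a closed irreducible algebraic curve. Assume that no non-zero vector in a complex rational representation tends to \(0\) along a branch of \(X\) at infinity. Then to each branch \(p\) one can attach \(g_p\in G\) and \(H_p\in\UU\) so that, for all \(\Gamma\) and \(x\),
\[
\ol{Xx}=Xx\cup\bigcup_p g_p\cdot\ol{H_px}.
\]
If \(X\) has only one branch \(p\) at infinity, the assumption always holds, and \(\ol{Xx}=g_p\cdot\ol{H_px}\).
\end{cor}

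Non-contraction cannot be omitted. If Theorem~\ref{thm:main} held for the diagonal subgroup of \(\SL_2(\R)\), then on a compact quotient each of its orbits would be closed or dense. For a contracting set \(X\) we obtain only a lower bound for \(\ol{Xx}\), from the non-contracting curves that \(X\) contains.

The proof of Theorem~\ref{thm:curve} follows the scheme of \cite{DM,MS,Shah,BSX}: non-divergence, avoidance of singular sets, and unipotent invariance. The first two steps normally use the fact that the functions \(|\gamma(t)v|\) are \((C,\alpha)\)-good in the sense of~\cite{KM}. This is false for \(e^t\), and no reparametrization makes it true for the span of \(1\), \(\log t\) and \(t\). The new ingredient is an inequality that compares a function only with its \emph{past} (Proposition~\ref{prop:remez}). It holds with constants independent of the norm, and this turns out to be enough for both steps. To pass from curves to sets, we show that every type has the same asymptotic coset as some definable curve. The use of types, and the final Baire category argument, are modelled on~\cite{PSnil}.

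\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we attach a coset to every non-contracting type. Theorem~\ref{thm:curve} and Corollary~\ref{cor:complex} are proved in \S\ref{sec:curves}, and Theorem~\ref{thm:main} in \S\ref{sec:general}. We use the basic facts of o-minimality~\cite{vdD} without comment.

\section{Asymptotic cosets of \texorpdfstring{\(\mu\)}{mu}-types}\label{sec:prelim}

\subsection{Groups generated by unipotents}
A Lie algebra generated by algebraic Lie algebras is algebraic. Hence each \(H\in\UU\) is the identity component of \(\bH(\R)\), where \(\bH\) is its Zariski closure. We need one representation that detects all these groups.

\begin{lem}\label{lem:V0}
There is a representation \(V_0\) of \(\SL_N\) such that, for every \(H\in\UU\), the group \(\bH\) is the stabilizer of a vector \(v_H\in V_0\).
\end{lem}
\begin{proof}
The group \(\bH\) is the Zariski closure of a product of at most \(N^2\) unipotent one-parameter groups. It is therefore the closure of the image of a polynomial map whose degree and number of variables are bounded in terms of \(N\). So \(\bH\) is the zero set of polynomials of degree at most some \(d=d(N)\).

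Let \(P\) be the space of polynomials of degree at most \(d\) in the matrix entries, with \(\SL_N\) acting by translation. Let \(I\subseteq P\) consist of those vanishing on \(\bH\). Then \(\bH\) is the stabilizer of \(I\), hence of the line \(\bigwedge^{\dim I}I\). Being generated by unipotents, \(\bH\) acts trivially on this line. Take \(V_0=\bigwedge^\bullet P\).
\end{proof}

Thus \(H\) is the identity component of the pointwise stabilizer of the fixed space \(V_0^H\). The Lie algebras of the groups in \(\UU\) are the subalgebras of \(\fg\) generated by nilpotent matrices, and they form a semialgebraic subset of the Grassmannian. It follows that \(\UU\) is a semialgebraic family.

\begin{fact}[\cite{BHM}]\label{fact:obs}
Let \(\bM\subseteq\bG\) be the stabilizer of a vector, or the identity component of such a stabilizer. Then every representation of \(\bM\) embeds in the restriction of a representation of \(\bG\).
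\end{fact}

\subsection{The coset attached to a point}
Let \(\RR\) be an elementary extension of \(\R\). Write \(\st\) for the standard part map, and \(\mu\subseteq G(\RR)\) for the group of elements with standard part \(1\). Let \(a\in G(\RR)\). A real vector \(v\) is \emph{\(a\)-bounded} if the coordinates of \(av\) are bounded by real numbers. The point \(a\) is \emph{non-contracting} if \(av\) is infinitesimal for no real \(v\neq0\). For curves, the next proposition is the construction of the hull in~\cite{BSX}. For unipotent \(G\), it gives the nearest coset of~\cite{PSnil}.

\begin{prop}\label{prop:hull}
Let \(a\in G(\RR)\) be non-contracting. There is a unique \(H\in\UU\) such that, in every representation, the \(a\)-bounded vectors are exactly the \(H\)-fixed ones. Moreover \(a\in\mu\cdot gH(\RR)\) for a unique coset \(gH\subseteq G\).
\end{prop}
\begin{proof}
Let \(\bM\) be the intersection of the stabilizers of all \(a\)-bounded vectors. By Noetherianity, and taking direct sums, \(\bM\) is the stabilizer of one \(a\)-bounded vector \(v_0\in V\). Let \(\bO\) be the algebraic orbit of \(v_0\), and let \(\partial\bO\) be its complement in its Zariski closure. Put \(y=\st(av_0)\).

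Suppose that \(y\in\partial\bO\). Choose a finite-dimensional \(\bG\)-stable space \(P\) of real polynomials that vanish on \(\partial\bO\) and do not all vanish at \(v_0\). Evaluation is an equivariant polynomial map \(e:V\to P^*\). Then \(e(v_0)\neq0\), while \(\st(a\,e(v_0))=e(y)=0\). This contradicts non-contraction, so \(y\in\bO(\R)\).

The \(G\)-orbits in \(\bO(\R)\) are open, hence also closed. So \(y=gv_0\) for some \(g\in G\). Using a continuous semialgebraic section of the orbit map near \(y\), we get \(a\in\mu\cdot gm\) with \(m\in M(\RR)\), where \(M=\bM(\R)\cap G\). After changing \(g\), we may assume \(m\in M^\circ(\RR)\).

Let \(H\) be generated by all unipotent one-parameter subgroups of \(M\). Up to isogeny, \(M^\circ/H\) is the product of a compact group and a split torus. Let \(\chi\) be a real character of \(\bM^\circ\). By Fact~\ref{fact:obs}, both \(\chi\) and \(\chi^{-1}\) occur on lines in representations of \(\bG\). By non-contraction, neither \(\chi(m)\) nor \(\chi(m)^{-1}\) is infinitesimal. Hence \(m\) is bounded modulo \(H\), and after changing \(g\) again we have \(a\in\mu\cdot gH(\RR)\).

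It follows that \(H\)-fixed vectors are \(a\)-bounded. Conversely, \(a\)-bounded vectors are fixed by \(\bM\), hence by \(H\). The group \(H\) is unique by Lemma~\ref{lem:V0}, and \(gH\) is the standard part of the image of \(a\) in \(G/H\).
\end{proof}

We call \(gH\) the \emph{asymptotic coset} of \(a\). It depends only on the \(\mu\)-type of \(a\) over \(\R\). The germs at \(+\infty\) of definable functions form an elementary extension of \(\R\), so the proposition applies to a non-contracting curve \(\gamma\). It gives
\begin{equation}\label{eq:correct}
\gamma(t)=\epsilon(t)\,g\,h(t),\qquad\epsilon(t)\to1,\quad h(t)\in H,
\end{equation}
with \(\epsilon\) and \(h\) definable. These are the \(g\) and \(H\) of Theorem~\ref{thm:curve}.

\begin{rmk}
The \(\mu\)-stabilizer of the type of \(a\) fixes \(\st(av_H)=gv_H\), so its identity component lies in \(gHg^{-1}\). It is usually much smaller. For the curve \((t,t^2)\) in \(\R^2\) it is a line, while \(H=\R^2\).
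\end{rmk}

\begin{lem}\label{lem:clock}
Every definable curve has a clock satisfying~\eqref{eq:clock}.
\end{lem}
\begin{proof}
The field \(K\) of germs generated over \(\R\) by the entries of \(\gamma\) has finite transcendence degree, and it contains every \(|\gamma(t)v|^2\). Suppose \(f_1,\dots,f_k\in K\) tend to \(+\infty\), with \(\log f_{j+1}=o(\log f_j)\). Distinct monomials in the \(f_j\) have distinct orders of growth, so the \(f_j\) are algebraically independent. Let \(\sigma\) be the last term of a longest such sequence, or \(\sigma=t\) if there is none. If \(f\in K\) tends to \(+\infty\), then \(f^n\ge\sigma\) eventually for some \(n\), since otherwise \(f\) would extend the sequence.
\end{proof}

\begin{eg}
Let \(G\) contain \(\SL_2(\R)\), and put
\[
\gamma(t)=\begin{pmatrix}1&e^t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
The coordinates of \(\gamma(t)v\) are polynomials in \(t\) and \(e^t\). So \(\gamma(t)v\) is either constant or grows at least linearly. It is constant only if \(v\) is fixed by both unipotent groups. Hence \(\gamma\) is non-contracting, its asymptotic coset is \(\SL_2(\R)\), and \(\sigma=t\) satisfies~\eqref{eq:clock}. Theorem~\ref{thm:curve} says that \(\gamma(t)x\) equidistributes in \(\ol{\SL_2(\R)x}\) for every \(x\).
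\end{eg}

\section{The case of curves}\label{sec:curves}

\subsection{A one-sided Remez inequality}
In this subsection \(E\) is a finite-dimensional real vector space of germs at \(+\infty\) of definable maps to \(\R^n\). We represent them on a common half-line, far enough out that all the functions involved are \(C^2\) and all clocks have positive derivative. For a clock \(\sigma\) and a set \(Y\), put \(\sigma(Y)=\int_Y\sigma'(t)\,dt\).

\begin{Def}
The pair \((E,\sigma)\) is \emph{forward \((C,\alpha)\)-good} if for every norm \(\|\cdot\|\) on \(\R^n\) there is \(T\) such that
\begin{equation}\label{eq:remez}
\sigma\bigl(\{t\in[a,b]:\|w(t)\|<\ve\|w(a)\|\}\bigr)\le C\ve^\alpha\,\sigma([a,b])
\end{equation}
for all \(w\in E\), \(\ve>0\) and \(T\le a<b\). It is \emph{forward good} if this holds for some \(C,\alpha>0\).
\end{Def}

Note that \(T\) may depend on the norm, but \(C\) and \(\alpha\) may not.

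\begin{lem}\label{lem:ops}
Let \(\tilde E\) be one of the following spaces:
\begin{enumerate}
\item \(BE\), where \(B(t)\) is a definable matrix tending to the identity;
\item \(E/\rho\), where \(\rho\) is a positive definable function not tending to \(0\);
\item \(\{w'/s':w\in E\}\), where \(s\) is a clock with \(\sigma'=O(s')\).
\end{enumerate}
If \((\tilde E,\sigma)\) is forward \((C,\alpha)\)-good, then \((E,\sigma)\) is forward good, with constants that depend only on \(C\), \(\alpha\) and \(E\).
\end{lem}
\begin{proof}
In case (1), for any given norm, \(B(t)^{\pm1}\) eventually have operator norm at most \(2\). In case (2), we have \(\rho(a)\le2\rho(t)\) for all large \(a\le t\). In both cases it suffices to replace \(\ve\) by \(4\ve\).

Consider case (3), and write \(\dot w=w'/s'\). By o-minimality there is \(\nu\) such that \(\ell\circ w\) has at most \(\nu\) intervals of monotonicity, for all \(w\in E\) and all linear forms \(\ell\). Given a norm, Auerbach's lemma provides linear forms \(\ell_1,\dots,\ell_n\) with \(\max|\ell_i|\le\|\cdot\|\le\sum|\ell_i|\). The function \(\phi=\sigma'/s'\) is positive, bounded and eventually monotone. So \(\phi(t)\le2\phi(t')\) for all large \(t'\le t\).

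We may assume that \(\|w(a)\|=1\) and \(\ve<1/2\), and that the set \(Y\) in~\eqref{eq:remez} is non-empty. Let \(t_1\) be the first point of \([a,b]\) with \(\|w(t_1)\|=1/2\), and put \(S=s([a,t_1])\). Then \(Y\subseteq[t_1,b]\), and \(\|\dot w(t_2)\|\ge1/(2S)\) for some \(t_2\in[a,t_1]\). By the hypothesis on \([t_2,b]\), the points of \(Y\) where \(\|\dot w\|<\ve^{1/2}/(2S)\) have \(\sigma\)-measure at most \(C\ve^{\alpha/2}\sigma([a,b])\).

Let \(Y'\) be the rest of \(Y\). At each point of \(Y'\) there is \(i\) with
\[
|\ell_i(w)|<\ve\quad\text{and}\quad|\ell_i(\dot w)|\ge\frac{\ve^{1/2}}{2nS}.
\]
On an interval where \(\ell_i\circ w\) is monotone, such points have \(s\)-measure at most \(4nS\ve^{1/2}\). Hence \(s(Y')\le4n^2\nu S\ve^{1/2}\). Since \(Y'\) lies to the right of \(t_1\),
\[
\sigma(Y')\le2\Bigl(\min_{[a,t_1]}\phi\Bigr)s(Y')\le8n^2\nu\,\ve^{1/2}\,\sigma([a,t_1]).\qedhere
\]
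\end{proof}

\begin{lem}\label{lem:slow}
Suppose that no non-zero element of \(E\) tends to \(0\). There are \(C,\alpha>0\) and a clock \(\sigma_0\) such that \((E,\sigma)\) is forward \((C,\alpha)\)-good for every clock \(\sigma\) with \(\sigma'=O(\sigma_0')\).
\end{lem}
\begin{proof}
We use induction on \(\dim E\), the case \(E=0\) being trivial. Elements with distinct orders of growth are linearly independent, so some non-zero \(w_0\in E\) has least order. By Lemma~\ref{lem:ops}(2) we may divide \(E\) by \(|w_0|\). The hypothesis still holds, and now the subspace \(E_b\) of bounded elements is non-zero.

The map \(w\mapsto\lim w\) is injective on \(E_b\). So there is a definable matrix \(B(t)\to1\) with \(B(t)w(t)=\lim w\) for all \(w\in E_b\). By Lemma~\ref{lem:ops}(1), we may assume that \(E_b\) consists of constants. If \(E=E_b\) we are done.

Otherwise choose \(w_1\in E\setminus E_b\) with \(|w_1'|\) of least order. Let \(s\) be a coordinate of \(\pm w_1\) such that \(s'\) is positive and of the same order as \(|w_1'|\). As \(w_1\) is unbounded, \(s\) is a clock. The space \(\{w'/s':w\in E\}\) has smaller dimension than \(E\), and none of its non-zero elements tends to \(0\). Let \(\sigma_1\) be the clock that induction provides for it. Take for \(\sigma_0\) whichever of \(s\) and \(\sigma_1\) has the smaller derivative, and apply Lemma~\ref{lem:ops}(3).
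\end{proof}

The clock \(\sigma_0\) may be much slower than the one in~\eqref{eq:clock}. The next proposition removes this defect.

\begin{prop}\label{prop:remez}
Let \(c>0\). Suppose that every \(w\in E\) is constant or satisfies \(|w(t)|\ge t^c\) for large \(t\). Then \(E\) is forward good for the clock \(t\), that is, for Lebesgue measure.
\end{prop}
\begin{proof}
We may take \(c\le1\) and rational. Assume first that \(E\) contains no non-zero constant. By Lemma~\ref{lem:slow}, \((t^{-c}E,\sigma)\) is forward \((C,\alpha)\)-good for some clock \(\sigma\) with \(\sigma'\) bounded. Since \(\sigma\) is unbounded and \(\sigma'\) is bounded, the limit of \(t\sigma''/\sigma'\) lies in \([-1,0]\). Put \(\eta=\min(1,c\alpha)\). Eventually \(t^{1+\eta}\sigma'\) is increasing and \(\sigma'/t\) is decreasing. So for large \(a\le b\),
\begin{equation}\label{eq:sigma}
\sigma([a,b])\le\frac{b\,\sigma'(b)}{\eta}\Bigl(\frac ba\Bigr)^{\eta},
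\qquad
\frac14\le\frac{\sigma'(t)}{\sigma'(b)}\le16\quad\text{on }[b/4,b].
\end{equation}
By the second estimate, \eqref{eq:remez} holds for \(E\) and Lebesgue measure whenever \(b\le4a\), with constants \((64C,\alpha)\).

Next let \(b\ge2a\) and \(w(a)\ne0\), and put \(\kappa=\max_{[b/2,b]}\|w\|/\|w(a)\|\). On \([b/2,b]\) we have \(\|t^{-c}w(t)\|\le\kappa(2a/b)^c\|a^{-c}w(a)\|\). So \eqref{eq:remez} for \(t^{-c}E\), together with~\eqref{eq:sigma}, gives
\[
\frac18\le\frac C\eta\,\kappa^\alpha\Bigl(\frac{2a}b\Bigr)^{c\alpha}\Bigl(\frac ba\Bigr)^{\eta}\le\frac{2^{c\alpha}C}{\eta}\,\kappa^\alpha .
\]
Hence \(\kappa\ge\kappa_0\), where \(\kappa_0\in(0,1]\) depends only on \(C,\alpha,c\).

Now let \(b>4a\). Cover \([a,b]\) by \([a,2a]\) and the intervals \(I_j=[2^ja,2^{j+1}a]\), where \(j\ge1\) and \(2^ja\le b\). We have just seen that \(\|w(a_j)\|\ge\kappa_0\|w(a)\|\) for some \(a_j\in[2^{j-1}a,2^ja]\). Apply the case of short intervals to \([a_j,2^{j+1}a]\). The points of \(I_j\) where \(\|w\|<\ve\|w(a)\|\) then have measure at most \(64C(\ve/\kappa_0)^\alpha2^{j+1}a\). Summing over \(j\) gives \eqref{eq:remez}, because \(\sum2^{j+1}a\le4b\le6(b-a)\).

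In the general case put \(s=t^{c/2}\). If \(w\in E\) is not constant, then \(|w'|\) is not \(o(t^{c-1})\), so \(|w'/s'|\ge s^{1/2}\) eventually. By the first case, with \(s\) as the variable, \((\{w'/s'\},s)\) is forward good. By Lemma~\ref{lem:ops}(3), so is \((E,s)\). Finally, for \(Y\subseteq[a,b]\) we have
\[
\Leb(Y)\le\frac{s(Y)}{s'(b)}\quad\text{and}\quad s([a,b])\le\frac2c\,s'(b)(b-a).
\]
This transfers the inequality to Lebesgue measure.
\end{proof}

\subsection{Escape of mass}\label{ss:escape}
We now start the proof of Theorem~\ref{thm:curve}. By~\eqref{eq:correct}, the accumulation points of \(\gamma(t)x\) lie in \(g\cdot\ol{Hx}\). By Lemma~\ref{lem:clock}, it therefore suffices to prove the statement about averages.

Functions in \(C_c(G/\Gamma)\) are uniformly continuous, so we may replace \(\gamma\) by the curve \(h\) of~\eqref{eq:correct}. We also take \(\sigma\) as the variable. By Proposition~\ref{prop:hull} and Fact~\ref{fact:obs}, we are then in the following situation.
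\begin{quote}
\((\ast)\) The curve \(\gamma\) lies in \(H\). In every representation of \(\bH\), a vector \(v\) that is not \(H\)-fixed satisfies \(|\gamma(t)v|\ge t^c\) for some \(c>0\) and all large \(t\).
\end{quote}
Only finitely many orders of growth occur in a given representation \(V\). So Proposition~\ref{prop:remez} applies to the space \(\{\gamma(t)v:v\in V\}\).

Replacing \(\Gamma\) by a conjugate, we assume that \(x=\Gamma\). Write \(\ol{Hx}=G_0x\), where \(G_0\supseteq H\) is closed and connected and \(\Gamma_0=G_0\cap\Gamma\) is a lattice in \(G_0\). We identify \(G_0x\) with \(G_0/\Gamma_0\), and let \(\pi:G_0\to G_0/\Gamma_0\) be the projection. The group \(G_0\) need not be algebraic. However, the exterior powers of \(\fg_0\), and of its quotients by ideals, are representations of \(\bH\).

Let \(\lambda_T\) be the image of normalized Lebesgue measure on \([t_1,T]\) under \(t\mapsto\pi(\gamma(t))\). We must show that \(\lambda_T\) tends to the \(G_0\)-invariant probability measure.

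The next lemma is a one-sided version of the argument of Kleinbock and Margulis in~\cite[\S4]{KM}. Let \(\PP\) be a partially ordered set whose chains have at most \(k\) elements, and let \(\rho>0\). Suppose we are given continuous positive definable functions \(\psi_\Delta\) on a half-line, for \(\Delta\in\PP\), such that
\[
\Leb\{t\in[a,b]:\psi_\Delta(t)<\ve\psi_\Delta(a)\}\le C\ve^\alpha(b-a)
\]
for all \(a<b\) and \(\ve>0\). Suppose also that, on each bounded interval, only finitely many \(\psi_\Delta\) take a value \(\le\rho\). Call \(t\) \emph{\(\ve\)-marked} if there is a chain \(\Sigma\subseteq\PP\), possibly empty, such that:
\begin{itemize}
\item \(\ve\rho\le\psi_\Delta(t)\le\rho\) for every \(\Delta\in\Sigma\);
\item \(\psi_\Delta(t)\ge\rho\) for every \(\Delta\notin\Sigma\) comparable with all elements of \(\Sigma\).
\end{itemize}

\begin{lem}\label{lem:chains}
Let \(b_{-1}\le b_0\le d\), and assume that every \(\psi_\Delta\) takes a value \(\ge\rho\) on \([b_{-1},b_0]\). The points of \([b_0,d]\) that are not \(\ve\)-marked have measure at most \(C_k\ve^\alpha(d-b_{-1})\), where \(C_0=0\) and \(C_k=2(C+C_{k-1})\).
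\end{lem}
\begin{proof}
We use induction on \(k\), the case \(k=0\) being trivial. Given \(b_i<d\), define \(b_{i+1}\in(b_i,d]\) as follows.
\begin{enumerate}
\item If some \(\psi_\Delta\) is \(\le\rho\) on an interval \([b_i,b]\) with \(b_i<b\le d\), let \(b_{i+1}\) be the largest such \(b\), over all \(\Delta\). Let \(\Delta_i\) attain it.
\item Otherwise, let \(b_{i+1}\le d\) be largest such that all \(\psi_\Delta>\rho\) on \((b_i,b_{i+1})\).
\end{enumerate}
By definability, the sets \(\{\psi_\Delta\le\rho\}\) have only finitely many boundary points in \([b_0,d]\) altogether. So the process is well defined and reaches \(d\).

If \(b_{i+1}<d\), then every \(\psi_\Delta\) takes a value \(\ge\rho\) on \([b_i,b_{i+1}]\). In case (1) this follows from the maximality of \(b_{i+1}\), and in case (2) it is clear. So at every step the hypothesis of the lemma holds for the triple \(b_{i-1}\le b_i\le b_{i+1}\).

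In case (2), all points of \((b_i,b_{i+1})\) are marked by the empty chain. In case (1), let \(\PP_i\) consist of the elements other than \(\Delta_i\) that are comparable with \(\Delta_i\). A point \(t\in[b_i,b_{i+1}]\) is \(\ve\)-marked for \(\PP\) if it is \(\ve\)-marked for \(\PP_i\) and \(\psi_{\Delta_i}(t)\ge\ve\rho\). By induction, the first condition fails on a set of measure at most \(C_{k-1}\ve^\alpha(b_{i+1}-b_{i-1})\). The second fails on a set of measure at most \(C\ve^\alpha(b_{i+1}-b_{i-1})\). Now sum over \(i\).
\end{proof}

We use the standard description of the cusps of a homogeneous space. It is obtained by dividing by the amenable radical and decomposing into irreducible lattices~\cite{Rag}. One then applies arithmeticity in higher rank~\cite{Mar} and reduction theory in rank one~\cite{GR}. Compare~\cite{Dani}.

\begin{fact}\label{fact:cusps}
There are finitely many semisimple quotients \(G_i\) of \(G_0\), in which the image \(\Gamma_i\) of \(\Gamma_0\) is a lattice, such that \(G_0/\Gamma_0\to\prod G_i/\Gamma_i\) is proper and each \(i\) is of one of the following kinds.
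\begin{enumerate}
\item \(\Ad\Gamma_i\) preserves a lattice \(\Lambda\subseteq\fg_i\). For each \(\ve>0\), the points \(y\Gamma_i\) such that \(\Ad(y)\Lambda\) has no non-zero vector shorter than \(\ve\) form a compact set.
\item There are a closed discrete \(\Gamma_i\)-invariant set \(\DD\subseteq\bigwedge^\bullet\fg_i\) not containing \(0\), and \(\ve_0>0\), such that for each \(y\in G_i\) all \(v\in\DD\) with \(|yv|<\ve_0\) agree up to sign. For each \(\ve>0\), the points \(y\Gamma_i\) with \(|yv|\ge\ve\) for all \(v\in\DD\) form a compact set.
\end{enumerate}
\end{fact}

\begin{prop}\label{prop:tight}
Every weak limit of the measures \(\lambda_T\), as \(T\to\infty\), is a probability measure.
\end{prop}
\begin{proof}
It suffices to treat one factor \(G_i/\Gamma_i\). Let \(T_0\) be given by Proposition~\ref{prop:remez} for \(\bigwedge^\bullet\fg_i\) with its Euclidean norm.

For a factor of kind (1), normalize \(\Lambda\) to have covolume \(1\). Let \(\PP\) be the set of its proper non-zero primitive subgroups, and let \(\psi_\Delta(t)\) be the covolume of \(\Ad(\gamma(t))\Delta\) in its span. For a factor of kind (2), let \(\PP=\DD/{\pm}\), with no two elements comparable, and let \(\psi_v(t)=|\gamma(t)v|\).

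Choose \(0<\rho\le1\) below all the values \(\psi_\Delta(T_0)\), and with \(\rho<\ve_0\) for kind (2). By Lemma~\ref{lem:chains} with \(b_{-1}=b_0=T_0\), the proportion of points of \([T_0,T]\) that are not \(\ve\)-marked is \(O(\ve^\alpha)\), uniformly in \(T\). It remains to see that, for \(\ve<1\), the marked times are mapped into a compact set.

For kind (2), at a marked time all \(\psi_v\) are at least \(\ve\rho\). For kind (1), let \(t\) be marked by \(\Sigma\), and let \(0\ne v\in\Lambda\). Let \(\Delta\) be the largest element of \(\Sigma\cup\{0\}\) not containing \(v\), and let \(\Delta'\) be the primitive subgroup spanned by \(\Delta\) and \(v\). Then \(\Delta'\) is comparable with all elements of \(\Sigma\). Putting \(\psi_0=\psi_\Lambda=1\), we obtain
\[
\ve\rho\le\psi_{\Delta'}(t)\le\psi_\Delta(t)\,|\Ad(\gamma(t))v|\le|\Ad(\gamma(t))v|.
\]
In both cases Fact~\ref{fact:cusps} gives the compact set.
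\end{proof}

\subsection{Singular sets}
We recall what is needed from Ratner's theorems~\cite{Rat1,Rat2} and from the linearization method~\cite{DM}, in the form given in \cite[\S\S2--3]{MS}.

Let \(\HH\) be the set of closed connected subgroups \(L\subseteq G_0\) such that \(L\cap\Gamma_0\) is a lattice in \(L\), and the \(\Ad\)-unipotent one-parameter subgroups of \(G_0\) contained in \(L\) generate a group that is ergodic on \(\pi(L)\). For \(W\in\UU\) contained in \(G_0\), and \(L\in\HH\), put
\[
N(L,W)=\{y\in G_0:y^{-1}Wy\subseteq L\},\qquad S(L,W)=\bigcup_{L'\in\HH,\ L'\subsetneq L}N(L',W).
\]
Let \(p_L\) span the line \(\bigwedge^{\dim L}\fl\) in \(V_L=\bigwedge^{\dim L}\fg_0\). Let \(A_L\subseteq V_L\) be the subspace of vectors whose exterior product with every element of \(\fw\) is zero. Then \(y\in N(L,W)\) if and only if \(yp_L\in A_L\).

\begin{fact}\label{fact:ratner}
The following hold for any lattice \(\Gamma_0\) in a connected Lie group \(G_0\).
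\begin{enumerate}
\item \(\HH\) is countable, and \(\ol{\pi(W)}=\pi(L)\) for some \(L\in\HH\) containing \(W\).
\item A \(W\)-invariant probability measure is concentrated on the union of the sets \(\pi(N(L,W)\setminus S(L,W))\). On such a set, almost every ergodic component is the \(yLy^{-1}\)-invariant measure on \(\pi(yL)\), for some \(y\in N(L,W)\).
\item The orbit \(\Gamma_0p_L\) is closed and discrete.
\item If \(y\in N(L,W)\setminus S(L,W)\), \(v\in\Gamma_0p_L\) and \(yv\in A_L\), then \(v=\pm p_L\).
\end{enumerate}
\end{fact}

Fix a weak limit \(\lambda\) of the measures \(\lambda_T\) along a sequence \(T\to\infty\).

\begin{prop}\label{prop:singular}
If \(\lambda\bigl(\pi(N(L,W)\setminus S(L,W))\bigr)>0\), then \(L\) is normal in \(G_0\).
\end{prop}
\begin{proof}
Put \(\DD=\Gamma_0p_L\). Suppose that some \(v\in\DD\) is \(H\)-fixed, and let \(N\) be its stabilizer in \(G_0\). The set \(N\Gamma_0=\{y:y^{-1}v\in\DD\}\) is closed and contains \(H\Gamma_0\), so it equals \(G_0\). As \(G_0\) is connected and \(\Gamma_0\) is countable, \(N=G_0\). Hence \(L\) is normal.

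Suppose now that no vector of \(\DD\) is \(H\)-fixed. We show that \(\lambda(\pi(Q))=0\) for every compact \(Q\subseteq N(L,W)\setminus S(L,W)\), which contradicts the hypothesis.

Let \(C,\alpha\) be given by Proposition~\ref{prop:remez} for \(V_L\). Fix \(R>\max_{y\in Q}|yp_L|\) and \(0<\ve<1\). For \(\eta>0\), consider the norm
\[
\|z\|=\max\bigl(\ve|z|/R,\ \dist(z,A_L)/\eta\bigr)
\]
on \(V_L\). We have \(\|yp_L\|<\ve\) for \(y\in Q\). Only finitely many \(v\in\DD\) satisfy \(|yv|\le2R/\ve\) for some \(y\in Q\). So by Fact~\ref{fact:ratner}(4), we can choose \(\eta\) such that \(\|yv\|\ge2\) for all \(y\in Q\) and all \(v\in\DD\setminus\{\pm p_L\}\). There is then an open set \(\Omega\supseteq Q\) such that
\begin{equation}\label{eq:unique}
\|yp_L\|<\ve\quad\text{and}\quad\|yv\|>1\qquad(y\in\Omega,\ v\in\DD\setminus\{\pm p_L\}).
\end{equation}

Let \(T_0\) be the threshold in~\eqref{eq:remez} for this norm. Only finitely many \(v\in\DD\) have \(\|\gamma(T_0)v\|<1\). By \((\ast)\), there is \(T_1\ge T_0\) after which all of these satisfy \(\|\gamma(t)v\|\ge1\).

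Fix \(T>T_1\). For each of the remaining \(v\in\DD\), consider the components of the set \(\{t\in[T_0,T]:\|\gamma(t)v\|<1\}\). This gives finitely many intervals in all. At the left endpoint \(a\) of each, the corresponding vector satisfies \(\|\gamma(a)v\|=1\). Choose a subfamily of these intervals with the same union and with multiplicity at most \(2\).

Suppose that \(t\in[T_1,T]\) and \(\pi(\gamma(t))\in\pi(\Omega)\). By~\eqref{eq:unique}, there is up to sign exactly one \(v\in\DD\) with \(\|\gamma(t)v\|<1\), and it satisfies \(\|\gamma(t)v\|<\ve\). So \(t\) lies in a chosen interval \(J\), and the vector belonging to \(J\) has norm less than \(\ve\) at time \(t\). By~\eqref{eq:remez}, such \(t\) have measure at most \(C\ve^\alpha\Leb(J)\) in \(J\), and at most \(2C\ve^\alpha T\) in total.

Since \(\pi(\Omega)\) is open, \(\lambda(\pi(Q))\le\lambda(\pi(\Omega))\le2C\ve^\alpha\). The constants \(C\) and \(\alpha\) do not depend on the norm, so we may let \(\ve\to0\).
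\end{proof}

\subsection{Peterzil--Steinhorn subgroups in a quotient}
The invariance of \(\lambda\) will come from the Peterzil--Steinhorn subgroups of \(\gamma\) in quotients of \(H\). The next lemma describes their generators. It uses Perron's theorem~\cite[Ch.~X, \S11]{Har}: if a continuous matrix \(B(u)\) tends to \(B_0\), and \(B_0\) has an eigenvalue with negative real part, then the equation \(dz/du=B(u)z\) has a non-zero solution tending to \(0\).

\begin{lem}\label{lem:PS}
Let \(V\) be a representation of \(\bH\) on which \(H\) acts non-trivially, and let \(A(t)\) be the operator by which \(\gamma(t)\) acts. Put
\[
\zeta=A'A^{-1},\qquad r=1/|\zeta|,\qquad\zeta_0=\lim_{t\to\infty}r(t)\zeta(t).
\]
Then \(\zeta_0\) is non-zero and nilpotent, \(r(t)=o(t)\), and \(r'(t)\to0\).
\end{lem}
\begin{proof}
By \((\ast)\) we have \(|A(t)|\ge t^c\) eventually. So \(\zeta\) is eventually non-zero, and the variable \(u=\int|\zeta|\,dt\) tends to infinity. The limit \(\zeta_0\) exists by o-minimality, and has norm \(1\). In the variable \(u\),
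\begin{equation}\label{eq:ode}
dA/du=(\zeta_0+o(1))A.
\end{equation}
By \((\ast)\), no non-zero solution \(Av\) tends to \(0\). By Perron's theorem, no eigenvalue of \(\zeta_0\) has negative real part. Since \(H\) is generated by unipotents, \(\tr\zeta_0=0\). Hence all eigenvalues are purely imaginary.

By~\eqref{eq:ode}, the almost periodic function \(s\mapsto\tr\exp(s\zeta_0)\) is the pointwise limit of the functions \(s\mapsto\tr\bigl(A(u+s)A(u)^{-1}\bigr)\) as \(u\to\infty\). These are monotone reparametrizations of members of a definable family, so they have a bounded number of intervals of monotonicity. The limit is therefore constant, and all eigenvalues of \(\zeta_0\) vanish.

A nilpotent operator has arbitrarily small operator norm for suitable norms on \(V\). So \eqref{eq:ode} gives \(\log|A|=o(u)\), and hence \(\log t=o(u)\). The definable function \(r/t=d(\log t)/du\) has a limit, which must then be \(0\). The limit of \(r'\) exists too, and must also be \(0\).
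\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
By Proposition~\ref{prop:tight}, \(\lambda\) is a probability measure. It suffices to show that it is \(G_0\)-invariant. Let \(W\in\UU\) be generated by all unipotent one-parameter subgroups of \(G_0\) that preserve \(\lambda\).

By Fact~\ref{fact:ratner}(2), there is \(L\in\HH\) with \(\lambda(\pi(N(L,W)))>0\). Choose it of least dimension, so that \(\lambda(\pi(S(L,W)))=0\). By Proposition~\ref{prop:singular}, \(L\) is normal in \(G_0\). Hence \(W\subseteq L\) and \(N(L,W)=G_0\). By Fact~\ref{fact:ratner}(2) again, \(\lambda\) is \(L\)-invariant. It follows that \(W\) is generated by all unipotent one-parameter subgroups of \(L\). In particular, \(W\) is normal in \(G_0\).

We claim that \(H\subseteq W\). Suppose not. The space \(V=V_0^W\) is stable under \(H\). By Lemma~\ref{lem:V0}, the kernel of \(\fh\to\operatorname{End}(V)\) is \(\fh\cap\fw\), so \(H\) acts non-trivially. Apply Lemma~\ref{lem:PS} to \(V\), and keep its notation. Since \(\fh\) is algebraic, the Jordan decomposition provides a nilpotent \(\xi\in\fh\) that acts on \(V\) as \(\zeta_0\). Then \(\xi\notin\fw\). We will show that \(\exp(s\xi)\) preserves \(\lambda\) for all \(s\in\R\), contrary to the definition of \(W\).

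The fibres of \(G_0/\Gamma_0\to G_0/L\Gamma_0\) are the \(L\)-orbits, and each carries a unique invariant probability measure. So an \(L\)-invariant measure is determined by its image in \(G_0/L\Gamma_0\). Both \(\lambda\) and \(\exp(s\xi)\lambda\) are \(L\)-invariant, so it suffices to compare their images.

Let \(\bar\gamma(u)\) be the image of \(\gamma\) in \(G_0/L\), as a function of \(u\). Since \(\fh\cap\fw\subseteq\fl\), we have \((d\bar\gamma/du)\bar\gamma^{-1}\to\xi\) in \(\fg_0/\fl\). Hence
\[
\bar\gamma(u+s)\bar\gamma(u)^{-1}\to\exp(s\xi)\quad\text{in }G_0/L.
\]
Let \(f\in C_c(G_0/L\Gamma_0)\), viewed as a function on \(G_0/L\). By uniform continuity,
\[
f(\exp(s\xi)\bar\gamma(u))-f(\bar\gamma(u+s))\to0.
\]
Now \(dt=r\,du\), and \(d(\log r)/du=dr/dt\to0\). So the density \(r\) changes by a factor \(1+o(1)\) when \(u\) is shifted by \(s\). This shift moves the endpoint \(t=T\) by \(O(r(T))=o(T)\). Therefore
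\[
\int_{t\le T}f(\bar\gamma(u+s))\,r\,du=\int_{t\le T}f(\bar\gamma(u))\,r\,du+o(T).
\]
Dividing by \(T\) and passing to the limit shows that the two images agree. This proves the claim.

Thus \(H\subseteq L\). Since \(\pi(L)\) is closed and \(\pi(H)\) is dense, \(L=G_0\). So \(\lambda\) is \(G_0\)-invariant.
\end{proof}

\subsection{Complex algebraic curves}
\begin{proof}[Proof of Corollary~\ref{cor:complex}]
We view \(G\) as a real algebraic group. Parametrize a branch at infinity by an algebraic function \(\gamma(z)\) on a punctured disc about \(0\).

Let \(V\) be a complex rational representation. Choose a basis \((e_j)\) adapted to the filtration by order of pole. Then \(\gamma(z)e_j=z^{-n_j}(e_j^0+O(z))\), and the vectors \(e^0_j\) with a given value of \(n_j\) are linearly independent. By hypothesis, all \(n_j\ge0\).

The complexification of any representation of the real group \(G\) embeds in some \(V\otimes\ol V\). Let \(v=\sum c_{jk}\,e_j\otimes\bar e_k\) be non-zero, and let \(n\) be the maximum of \(n_j+n_k\) over \(c_{jk}\neq0\). Then
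\[
\gamma(z)v=P(z,\bar z)+O(|z|^{1-n}),
\]
where \(P\) is a non-zero vector-valued Laurent polynomial, homogeneous of degree \(-n\). If \(n=0\), then \(P\) is constant, so \(\gamma(z)v\) has a non-zero limit as \(z\to0\).

Consider the real curve \(z(t)=e^{-t}(1+i/t)\). Along it, \(P\) equals \(e^{nt}\) times a non-zero rational function of \(t\). So \(\gamma(z(t))v\) is unbounded when \(n>0\). Thus \(\gamma(z(t))\) is a non-contracting curve, definable in the real exponential field, which is o-minimal~\cite{Wil}. Let \(gH\) be its asymptotic coset.

The vector \(v_H\) is bounded along this curve, so it has \(n=0\), and \(\gamma(z)v_H\to gv_H\) as \(z\to0\). The map \(G/H\to Gv_H\) is a finite covering and the punctured disc is connected. Hence \(\gamma(z)H\to gH\). So all accumulation points of \(\gamma(z)x\) lie in \(g\cdot\ol{Hx}\). By Theorem~\ref{thm:curve}, every point of this set occurs. This proves the first statement.

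If there is only one branch, a regular function on \(X\) that is bounded along it is constant. So the hypothesis holds, and \(y\mapsto ye_j\) is constant on \(X\) whenever \(n_j=0\). Hence \(y\mapsto yv_H\) is constant on \(X\). As \(X\) is connected, \(X\subseteq gH\), and the second statement follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:general}

In this section \(X\subseteq G\) is definable and non-contracting. Every point of \(X(\RR)\), in every elementary extension \(\RR\), is then non-contracting, and so has an asymptotic coset.

\subsection{From types to curves}
Let \(\mathcal{A}\) be the set of pairs \((g,\fh)\) such that \(gH\) is the asymptotic coset of a definable curve in \(X\). Here \(H\in\UU\) is the group with Lie algebra \(\fh\).

\begin{prop}\label{prop:types}
The set \(\mathcal{A}\) is definable. If \(gH\) is the asymptotic coset of a point of \(X(\RR)\), for any \(\RR\), then \((g,\fh)\in\mathcal{A}\).
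\end{prop}
\begin{proof}
Let \(F\) be the space of functions on \(G\) spanned by \(1\) and the matrix coefficients of \(V_0\). Let \(B_\ve\) be the \(\ve\)-ball about \(1\) in \(G\). Consider the following condition on \(g\in G\) and \(H\in\UU\). There are a basis \(f_1,\dots,f_q\) of \(F\) and an index \(k\), with \(f_k=1\), such that:
\begin{enumerate}
\item for every \(\ve>0\) there is \(y\in X\cap B_\ve gH\) with \(|f_{j+1}(y)|\le\ve|f_j(y)|\) for all \(j<q\);
\item a vector \(v\in V_0\) is \(H\)-fixed if and only if all coordinates of \(y\mapsto yv\) lie in the span of \(f_k,\dots,f_q\).
\end{enumerate}
This condition is definable, because \(\UU\) is a semialgebraic family. It suffices to show that it holds for the asymptotic coset of every point, and that it implies \((g,\fh)\in\mathcal{A}\).

Let \(gH\) be the asymptotic coset of \(a\in X(\RR)\). The values \(f(a)\), for \(f\in F\), form a finite-dimensional real subspace of \(\RR\). If two non-zero elements have the same order of magnitude, a real linear combination of them has smaller order. So this subspace has a basis containing \(1\), in which each element is infinitesimal relative to the preceding one. Lift it to \(F\), taking the constant function \(1\) as the lift of \(1\), and append a basis of \(\{f:f(a)=0\}\).

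For this basis, \(f(a)\) is bounded exactly when \(f\) lies in the span of \(f_k,\dots,f_q\). So (2) follows from Proposition~\ref{prop:hull}. For each real \(\ve\), the point \(a\) witnesses (1) in \(\RR\). Hence (1) holds in \(\R\).

Conversely, assume (1) and (2). By definable choice, there is a definable curve \(\gamma\) in \(X\) such that \(\gamma(t)\) witnesses (1) for \(\ve=1/t\). A function \(f\in F\) is bounded along \(\gamma\) exactly when it lies in the span of \(f_k,\dots,f_q\). By (2), the \(\gamma\)-bounded vectors of \(V_0\) form the space \(V_0^H\). By Lemma~\ref{lem:V0}, the group attached to \(\gamma\) is \(H\). Finally, \(\gamma(t)\in B_{1/t}\,gH\), so the asymptotic coset of \(\gamma\) is \(gH\).
\end{proof}

\begin{cor}\label{cor:union}
For every lattice \(\Gamma\) and every \(x\in G/\Gamma\),
\[
\ol{Xx}=\bigcup_{(g,\fh)\in\mathcal{A}}g\cdot\ol{Hx}.
\]
\end{cor}
\begin{proof}
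The inclusion \(\supseteq\) is Theorem~\ref{thm:curve}. For the converse, suppose that \(y_nx\to x'\) with \(y_n\in X\). The sequence \((y_n)\) defines a point of \(X(\RR)\), where \(\RR\) is a non-principal ultrapower of \(\R\). Let \(gH\) be its asymptotic coset. Then \(y_n=\epsilon_ngh_n\) with \(h_n\in H\), where \(\epsilon_n\to1\) along the ultrafilter. So \(gh_nx\to x'\) along the ultrafilter, and \(x'\in g\cdot\ol{Hx}\). By Proposition~\ref{prop:types}, \((g,\fh)\in\mathcal{A}\).
\end{proof}

\subsection{Finitely many groups}
The set \(\ol{Hx}\) does not vary definably with \(H\), as lines in a torus already show. The next lemma allows us to work with generic \(H\). We embed the Grassmannian of \(\fg\) semialgebraically in a Euclidean space, and write points of \(\mathcal{A}\) as \(z=(g_z,\fh_z)\).

\begin{lem}\label{lem:cells}
Every definable subset of \(\mathcal{A}\) is a finite union of cells \(Z\) with the following property. The span of \(\{\fh_z:z\in U\}\) is the same for all non-empty open subsets \(U\subseteq Z\).
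\end{lem}
\begin{proof}
It suffices to treat a cell \(Z\), and we use induction on its dimension. For \(z\in Z\), let \(s(z)\) be the span of the \(\fh_{z'}\), where \(z'\) ranges over a sufficiently small neighbourhood of \(z\) in \(Z\). This is a definable function of \(z\), and \(s(z')\subseteq s(z)\) for \(z'\) near \(z\).

Decompose \(Z\) into cells on which \(\dim s\) is constant. The cells of full dimension are open in \(Z\). On each of them \(s\) is locally constant, hence constant, so they have the required property. The other cells are handled by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pairs in \(\mathcal{A}\) with \(\fh=0\) come from bounded curves. They contribute exactly \(\ol Xx\) to the union in Corollary~\ref{cor:union}. Write the rest of \(\mathcal{A}\) as \(Z_1\cup\dots\cup Z_m\), as in Lemma~\ref{lem:cells}. Let \(M_i\in\UU\) be generated by the groups \(H_z\), for \(z\in Z_i\). Let \(D_i\) be a definable set of representatives for the cosets \(g_zM_i\), for \(z\in Z_i\). These data depend only on \(X\).

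We first bound \(\dim D_i\). Put \(v=v_{M_i}\). For \(z\in Z_i\), the group \(H_z\) is non-trivial and fixes \(v\). So there is an unbounded curve \(\gamma\) in \(X\) with \(\gamma(t)v\to g_zv\). Hence \(\{0\}\times D_iv\) lies in the frontier of the definable set
\[
\{(1/|y|,\,yv):y\in X\},
\]
and has dimension less than \(\dim X\). Since \(M_i\) has finite index in the stabilizer of \(v\), the map \(D_i\to D_iv\) has finite fibres. So \(\dim D_i<\dim X\).

Now fix \(\Gamma\) and \(x\). Replacing \(\Gamma\) by a conjugate, assume that \(x=\Gamma\). Since \(H_z\subseteq M_i\) for \(z\in Z_i\), Corollary~\ref{cor:union} gives
\[
\ol{Xx}\subseteq\ol Xx\cup\bigcup_iD_i\cdot\ol{M_ix}.
\]

For the reverse inclusion, we use Fact~\ref{fact:ratner}(1) for the lattice \(\Gamma\) in \(G\). Suppose that \(L\in\HH\) does not contain \(M_i\). The closed set \(\{z\in Z_i:\fh_z\subseteq\fl\}\) is then a proper subset of \(Z_i\), so it has empty interior by Lemma~\ref{lem:cells}. There are only countably many such \(L\). By Baire's theorem, the points \(z\) that lie in none of these sets are dense in \(Z_i\).

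For such \(z\), write \(\ol{H_zx}=Lx\) with \(L\in\HH\) and \(H_z\subseteq L\). Then \(L\) contains \(M_i\), so \(\ol{H_zx}=\ol{M_ix}\). By Corollary~\ref{cor:union},
\[
g_z\cdot\ol{M_ix}\subseteq\ol{Xx}
\]
for a dense set of \(z\in Z_i\). Since \(\ol{Xx}\) is closed, this holds for all \(z\in Z_i\). Therefore \(D_i\cdot\ol{M_ix}\subseteq\ol{Xx}\), which completes the proof.
\end{proof}

\end{document}
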